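\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Monopole diffusion in ice models]{Ice models: fractional and normal diffusion of a monopole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In an ice model the edges of a lattice carry a divergence free field. A monopole is a vertex where the divergence equals one. It moves by lowering the field on the edge that it crosses, and so rewrites its own environment. We study the mean square displacement of a single monopole, uniformly in the volume. For square ice we prove that in equilibrium it lies between $ct^{1/2}$ and $Ct^{1-\delta}$ for some $\delta>0$. This establishes the fractional diffusion predicted from simulations, and excludes both normal diffusion and a merely logarithmic correction to it. In every dimension $d\ge3$ we prove that the monopole of the spin-$S$ ice model is diffusive when $S$ is large.
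\end{abstract}
\maketitle

{\sl MSC 2020 subject classifications}: 60K35, 60K50, 82C20.

{\sl Keywords}: square ice, spin ice, monopole, anomalous diffusion, reflection positivity.

\section{Introduction}

Ice models are lattice systems in which every edge carries an arrow, or more generally a bounded flux, and the net flux out of every vertex is zero. This constraint is the \emph{ice rule}. It governs proton disorder in water ice and the low energy states of spin ice magnets. Reversing one arrow violates the rule at two vertices, and the two defects are called \emph{monopoles} \cite{CMS}. A monopole can then move at no energy cost by reversing further arrows. The line of reversed arrows that it leaves behind is its \emph{Dirac string}. This hopping is the standard model for the relaxation of spin ice at low temperature \cite{Ryz,JH}. It is also the elementary step of worm algorithms \cite{PS}.

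The first question about this dynamics is whether an isolated monopole diffuses. Two features set it apart from the usual tagged particle problems. The environment has long range correlations and changes only where the monopole passes, so its memory is never refreshed. Moreover, the displacement of the monopole equals minus the change of the total magnetization. Hence no cycle of moves produces a net displacement, and the local exchanges that prove positivity of self-diffusion in lattice gases do not exist. The expected answer depends on the dimension.

\smallskip\noindent\emph{Two dimensions.}
Nisoli \cite{Nis} proposed that monopoles in square ice are subdiffusive. Sutcliffe and Rau \cite{SR} observed this numerically and related it to the low temperature behavior of the thermal conductivity. Rakala, Damle and Dhar \cite{RDD} found a similar effect for worms in frustrated Ising models. Chakraborty, Heyl and Moessner \cite{CHM} measured a mean square displacement $t^{0.86}$ and argued that a power law persists for all times. More recently, Pei, Castelnovo and Moessner \cite{PCM} reported velocity correlations consistent with a $1/t$ decay, a borderline case that would suggest logarithmic corrections instead.

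\smallskip\noindent\emph{Three and more dimensions.}
Here normal diffusion is expected \cite{CHM}. It is seen, with long time tails, in simulations of pyrochlore spin ice \cite{PCM}.

\smallskip
These works are numerical or heuristic. The rigorous results that we know concern the static model, for instance the height fluctuations of square ice \cite{DHLRR}, or mixing times of related chains in finite volume \cite{MW}. They do not decide the question in any dimension.

In this paper we prove that the monopole of square ice is subdiffusive by a power, both in equilibrium and when it is created next to its antimonopole as in \cite{CHM} (Theorem \ref{th:upper}). We also give a polynomial lower bound (Theorem \ref{th:lower}). For $d\ge3$ we prove normal diffusion in the spin-$S$ model with $S$ large (Theorem \ref{th:high}). We do not identify the planar exponent, and the case $d=3$, $S=1/2$ remains open.

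The planar upper bound is related to the subdiffusivity of random walk on critical percolation clusters \cite{Kes,GL}, where all open paths are tortuous \cite{AB}. In square ice, however, there are directed paths along which the monopole could move ballistically. What we show is that a straight Dirac string can be detected from a distance, so that the configuration is atypical either before or after the monopole has passed. For $d\ge3$ we show that a sufficiently random string cannot be detected. For this we use the unpredictable paths of \cite{BPP,HM} in a second moment argument, as was done for other purposes in \cite{AMMSS,GS}. Lower bounds on diffusion coefficients obtained by testing a variational formula on sequences of allowed moves appear in \cite{Spo}, in \cite{BT} for constrained dynamics, and in the language of flows in \cite{Sha}.

Section \ref{s:model} defines the model and states the results, and Section \ref{s:tools} collects three general tools. Section \ref{s:visible} proves that straight strings are visible in square ice (Proposition \ref{p:good}). Section \ref{s:tort} deduces the planar upper bound and Section \ref{s:aux} proves the planar lower bound. Section \ref{s:high} treats $d\ge3$ and is independent of Sections \ref{s:visible}--\ref{s:aux}.

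\section{Model and results}\label{s:model}

Let $d\ge2$, let $L\ge4$ be a power of two, and put $\T=(\Z/L\Z)^d$ and $N=L^d$. Fix $S\in\{\frac12,1,\frac32,\dots\}$. A \emph{configuration} is a function $\sigma$ on ordered pairs of neighboring vertices, with values in $\{-S,-S+1,\dots,S\}$, such that $\sigma(x,y)=-\sigma(y,x)$. Put
\[
\dv\sigma(x)=\sum_{y\sim x}\sigma(x,y).
\]
The ice rule holds at $x$ if $\dv\sigma(x)=0$. When $S=1/2$ we draw an arrow from $x$ to $y$ if $\sigma(x,y)=1/2$. \emph{Square ice} is the case $d=2$, $S=1/2$.

Let $Z(x,z)$ be the number of configurations with $\dv\sigma=\delta_x-\delta_z$, and let $Z(x,z;B)$ be the number of those that lie in a set $B$. We write $Z=Z(0,0)$. The state space is
\[
\Omega=\bigcup_{x\in\T}\Omega_x,\qquad \Omega_x=\{\sigma:\dv\sigma=\delta_x-\delta_0\}.
\]
A state in $\Omega_x$ has a monopole at $x$ and a fixed antimonopole at the origin. On $\Omega_0$ the two have annihilated. We denote by $\pi$ and $\mu$ the uniform measures on $\Omega$ and $\Omega_0$.

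The step from $x$ to a neighbor $y$ is \emph{allowed} in $\sigma$ if $\sigma(x,y)>-S$. In that case let $\sigma^{xy}$ be obtained by lowering $\sigma(x,y)$ by one. If $\sigma\in\Omega_x$ then $\sigma^{xy}\in\Omega_y$, and we call this move a \emph{hop}. The process $(\sigma_t)_{t\ge0}$ has generator
\[
\cL g(\sigma)=\sum_{y\sim x}\mathbf 1_{\{\sigma(x,y)>-S\}}\,[g(\sigma^{xy})-g(\sigma)],\qquad\sigma\in\Omega_x .
\]
The reverse of a hop is a hop, so $\cL$ is a symmetric matrix and $\pi$ is reversible. Let $X_t\in\Z^d$ be the sum of the steps made by the monopole up to time $t$. The subscript of $\E$ indicates the initial law.

\begin{theorem}\label{th:upper}
For square ice there are $\delta>0$ and $C<\infty$ such that, for all $t\ge1$ and $L\ge t$,
\[
\E_\pi|X_t|^2\le Ct^{1-\delta}\qquad\text{and}\qquad\E_\mu|X_t|^2\le Ct^{1-\delta}.
\]
\end{theorem}

\begin{theorem}\label{th:lower}
For square ice there is $c>0$ such that, for all $t\ge1$,
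\[
\liminf_{L\to\infty}\E_\pi|X_t|^2\ge ct^{1/2}.
\]
\end{theorem}

\begin{theorem}\label{th:high}
Let $d\ge3$. There is $S_0(d)$ such that for every $S\ge S_0(d)$ there are $c>0$ and $L_0$ with
\[
ct\le\E_\pi|X_t|^2\le 2dt\qquad\text{for all }L\ge L_0\text{ and }0\le t\le L^2 .
\]
\end{theorem}

\begin{remark}
For square ice, \eqref{e:charge} and Lemma \ref{l:chi} show that under $\pi$ the distance between the two charges tends to infinity in probability as $L\to\infty$. So the equilibrium statements do concern an isolated monopole.
\end{remark}

The constants $c,C$ below may change from line to line and never depend on $L$ or $t$.

\section{Variational formula, chessboard estimate and switching}\label{s:tools}

Let $M(\sigma)=\sum_x\sigma(x,x+e_1)$ be the first component of the magnetization. By the definition of a hop,
\[
X_t\cdot e_1=M(\sigma_0)-M(\sigma_t).
\]
Let $\cE(g)=-\pi(g\cL g)$, and let $|\nabla g|(\sigma)$ be the largest change of $g$ in one hop from $\sigma$. Then $\pi(|\nabla g|^2)\le2\cE(g)$. Define
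\[
V(t)=\inf_{g:\Omega\to\R}\big\{t\,\cE(g)+\pi\big((M-g)^2\big)\big\}.
\]

\begin{lemma}\label{l:var}
We have $2dV(t)\le\E_\pi|X_t|^2\le4dV(t)$ and $\E_\pi|X_t|^2\le2dt$.
\end{lemma}

\begin{proof}
Put $A=-\cL$. By symmetry between the coordinates,
\[
\E_\pi|X_t|^2=2d\,\pi\big(M(1-e^{-tA})M\big),\qquad V(t)=\pi\big(M\,tA(1+tA)^{-1}M\big).
\]
Now use $\frac{a}{1+a}\le1-e^{-a}\le\min(a,\frac{2a}{1+a})$ for $a\ge0$, and $\cE(M)\le1$.
\end{proof}

We next recall the chessboard estimate. Fix a finite symmetric set of values, and let $\sum_\sigma$ run over all antisymmetric functions on edges with these values, with no condition on the divergence. A reflection $\theta$ in a hyperplane $x_i\in\Z+\frac12$ acts by
\[
(\theta\sigma)(x,y)=-\sigma(\theta x,\theta y).
\]
It preserves the values on the edges crossing the mirror, and it maps the ice rule at $x$ to the ice rule at $\theta x$. The counting measure is a product measure, so it is reflection positive.

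The \emph{grid} based at $a\in\T$ is the family of cubes $a+sv+\{0,\dots,s-1\}^d$, where $v\in\Z^d$ and $s\le L/2$ is a power of two. A function is \emph{attached} to a cube $Q$ if it depends only on the edges with an endpoint in $Q$. If $f\ge0$ is attached to $Q$, repeated reflections in the faces of $Q$ produce one copy of $f$ for each of the $N/|Q|$ cubes of that size in the grid. Put
\[
\|f\|=\Big(\sum_\sigma\ \prod\{\text{copies of }f\}\Big)^{|Q|/N}.
\]

\begin{lemma}\label{l:chess}
Suppose that cubes $Q$ of one grid, possibly of different sizes, partition $\T$, and that $f_Q\ge0$ is attached to $Q$. Then $\sum_\sigma\prod_Qf_Q\le\prod_Q\|f_Q\|$.
\end{lemma}

\begin{proof}
For cubes of equal size this is the chessboard estimate \cite{FILS,Bis}. Suppose that $f$ is a product of functions $f_i$ attached to the $2^d$ children of a cube. Applying the equal size estimate to the sum that defines $\|f\|$ gives $\|f\|\le\prod_i\|f_i\|$. The general case follows by induction.
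\end{proof}

With values in $\{-S,\dots,S\}$, the indicator of the ice rule on $Q$ has norm $Z^{|Q|/N}\ge1$, and the function $1$ attached to one vertex has norm $(2S+1)^d$. In particular
\begin{equation}\label{e:charge}
Z(x,z)\le(2S+1)^{2d}Z .
\end{equation}

The last tool is an inequality of Simon--Lieb type \cite{Lieb}. Its proof uses the pairings of \cite{MW}. A \emph{trail} is a path with no repeated edge.

\begin{lemma}\label{l:switch}
Consider square ice. Let $\Lambda\subset\T$ contain $x$ but not $0$, and let $\partial\Lambda$ be the set of its vertices that have a neighbor outside $\Lambda$. If $B$ depends only on edges with both endpoints in $\Lambda$, then
\[
Z(x,0;B)\,Z\le\sum_{z\in\partial\Lambda}Z(x,z;B)\,Z(z,0).
\]
\end{lemma}

\begin{proof}
Take $\sigma\in\Omega_x\cap B$ and $\sigma'\in\Omega_0$. Let $H$ be the set of edges where they disagree, oriented as in $\sigma$. Outside $\Lambda$ every vertex has as many incoming as outgoing edges of $H$, except that $0$ has one extra incoming edge. At each vertex outside $\Lambda$, pair incoming with outgoing edges, leaving one edge unpaired at $0$. The number of ways to do so depends only on the degrees in $H$. Give each choice the inverse of this number as its weight. The total weight of the triples $(\sigma,\sigma',\text{pairing})$ is $Z(x,0;B)Z$.

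Follow the unpaired edge backwards from $0$, and continue according to the pairing. This trail can only stop by entering $\Lambda$, at some $z\in\partial\Lambda$. Exchange $\sigma$ and $\sigma'$ along it. The new configurations have divergences $\delta_x-\delta_z$ and $\delta_z-\delta_0$, and the first is still in $B$. The same pairing is admissible for them, now with an unpaired outgoing edge at $0$, and it has the same weight. The trail can be recovered from the pairing, so the map is injective.
\end{proof}

\section{Visibility of Dirac strings}\label{s:visible}

In this section and the next two we consider square ice. Here we define good squares. We show that a straight string cannot be laid across a square that is good both before and after (Lemma \ref{l:string}), and that squares are good with high probability (Proposition \ref{p:good}).

Call the faces of the lattice even and odd as on a chessboard. A face lies in a region if its center does. In a rectangle where the ice rule holds, the arrows define a \emph{height function} $h$ on the faces, up to an additive constant: $h$ increases by one across an arrow that points to the left, and decreases by one otherwise. We take $h$ even on even faces. A \emph{level path} is a sequence of diagonally adjacent even faces of equal height. If a square is crossed by level paths both horizontally and vertically, then all these crossings have the same height, since each horizontal one meets each vertical one. We call it the height of the square.

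A \emph{probe} of size $n$, center $u\in\R^2$ and direction $e\in\{e_1,e_2\}$ is the pair of squares $u\pm7ne+[-n,n]^2$. If both squares have a height, let $D$ be the height of the first minus that of the second. Otherwise $D$ is undefined and we set $\sgn D=0$. The \emph{box} of the probe is $u+[-Tn,Tn]^2$. Here $T\ge64$ is an absolute constant, a power of two, fixed in Lemma \ref{l:probe}.

\begin{definition}[Good squares]
Let $m,n$ be powers of two and let $Q$ be a square of side $s=64Tmn$ of a grid. Fix a square lattice of mesh $n$ in $Q$. Take two points $a,b$ of this lattice, at distance at least $s/20$ from the boundary of $Q$ and at least $s/10$ from each other. A \emph{row} consists of the $m$ probes of size $n$ with centers $a+i(b-a)/m$, $1\le i\le m$, and a common direction. It is \emph{balanced} if
\[
\Big|\sum_{i=1}^m\sgn D_i\Big|<\#\{i:D_i=0\}.
\]
The square $Q$ is \emph{good} if the ice rule holds on $Q$ and all rows in $Q$ are balanced.
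\end{definition}

There are at most $Cm^4$ rows in $Q$. The boxes of the probes of one row are disjoint and lie well inside $Q$. We always assume that $n$ exceeds a large absolute constant $n_0$.

\begin{lemma}\label{l:string}
Let $\ell$ be a line, and let $y\in\ell\cap Q$ be at distance at least $s/7$ from the boundary of $Q$. Suppose that $\sigma'$ is obtained from $\sigma$ by hops, during which the monopole stays within distance $n$ of $\ell$ and within distance $L/4$ of $y$. Suppose that its initial and final positions project onto $\ell$ on opposite sides of $y$, at distance at least $2s$ from $y$. Then $Q$ is not good for both $\sigma$ and $\sigma'$.
\end{lemma}

\begin{proof}
Suppose that it is. Choose $a,b$ within distance $n$ of the two points of $\ell$ at distance $s/16$ from $y$. Choose a direction $e$ that makes an angle at least $\pi/4$ with $\ell$. This defines a row whose centers are within distance $n$ of $\ell$. The two squares of each probe lie on opposite sides of $\ell$, at distance at least $(7/\sqrt2-\sqrt2-1)n>2n$ from it. So the hops change no arrow in these squares, and $D_i$ is defined for $\sigma$ exactly when it is defined for $\sigma'$.

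A straight line of faces joining the two squares cuts the strip visited by the monopole and separates its initial and final positions. The net number of times that the monopole crosses it is therefore $\pm1$, with the same sign for all probes. After exchanging $\sigma$ and $\sigma'$ if necessary, $D_i'=D_i+2$ whenever $D_i$ is defined. Since the $D_i$ are even,
\[
\sum_i\sgn D_i'-\sum_i\sgn D_i=\#\{i:D_i=0\}+\#\{i:D'_i=0\}.
\]
So the row cannot be balanced for both configurations.
\end{proof}

\begin{proposition}\label{p:good}
Let $f_Q$ be the indicator that the ice rule holds on $Q$ but $Q$ is not good. If $L\ge s^2$, then
\[
\|f_Q\|\le\zeta Z^{|Q|/N},\qquad\zeta=Cm^4e^{-cm},
\]
where $c,C$ are absolute constants.
\end{proposition}

We need the following two results of Duminil-Copin, Harel, Laslier, Raoufi and Ray. Part (a) is used only in Section \ref{s:aux}.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.3]{DHLRR}}]\label{t:rsw}
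\leavevmode

{\rm(a)} For the uniform single valued height function on the torus, the mean square height difference between two faces at distance $\rho$ is at least $c\log\rho$.

{\rm(b)} For all $\rho,R,\e>0$ there is $c>0$ such that the following holds for large $n$. Let a circuit of diagonally adjacent even faces lie in $[-Rn,Rn]^2$ and surround $[-\rho n,\rho n]\times[-n,n]$ at distance at least $\e n$. For the uniform height function that vanishes on the circuit, this rectangle is crossed horizontally by a level path of height $2$ with probability at least $c$.
\end{theorem}

Cut the torus along one row and one column of vertices, which we call the seam. Let $\mu'$ be uniform on the configurations that obey the ice rule off the seam. By Lemma \ref{l:chess} there are at most $4^{2L}Z$ of them, so
\begin{equation}\label{e:free}
\mu\le4^{2L}\mu'.
\end{equation}
Under $\mu'$ the height function is defined on an $L\times L$ array of faces. Call $h\bmod4$ the \emph{label} of a face, the additive constant being uniform in $\{0,2\}$. Even faces have labels in $\{0,2\}$ and odd faces in $\{1,3\}$. The labelling is uniform subject to one constraint: at each interior vertex, at least one of the two diagonal pairs of faces has equal labels.

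Join two diagonally adjacent odd faces if the other two faces at their common vertex have different labels. Given the even labels, the odd labels are then constant on the components of this graph, and they are independent and uniform on different components. The next lemma is known in similar settings \cite{GP,Lis}; we include the short proof for our boundary condition.

\begin{lemma}\label{l:fkg}
The law of the even labels under $\mu'$ is strictly positive and satisfies the FKG lattice condition.
\end{lemma}

\begin{proof}
The weight of an even labelling is $2^k$, where $k$ is the number of components just described. The planar dual of the diagonal graph on odd faces is the diagonal graph on even faces, with the even faces on the border of the array merged into one vertex. Let $E_j$ be the set of dual edges whose two faces both have label $j$. By Euler's formula, $k-1$ is the cycle rank of $E_0\cup E_2$. The graphs $E_0$ and $E_2$ share at most the merged vertex, so their cycle ranks add. Cycle rank is increasing and supermodular as a function of the edge set. Hence the cycle ranks of $E_0$ and $E_2$ are supermodular functions of the labelling.
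\end{proof}

Consider the rectangle of size $2n\times16n$ spanned by a probe. The probe is \emph{linked} if this rectangle is crossed in the long direction, and both squares in the other direction, by paths of even faces of label $2$. These are level paths, so a linked probe has $D=0$. The probe is \emph{screened} if its box contains a circuit of even faces of label $2$ around $u+[-9n,9n]^2$. Both events depend only on the even labels in the box.

\begin{lemma}\label{l:probe}
There are absolute constants $p>0$ and $T$ with the following property. Under $\mu'$, given any even labels outside its box, a probe is linked with probability at least $p$ and screened with probability at least $1-p/16$.
\end{lemma}

\begin{proof}
Consider a rectangle with long side $\rho$ and aspect ratio at most $8$. Condition on the even labels outside any region that contains the concentric square of side $5\rho$. We claim that a crossing of label $2$ has probability at least $c$. By Lemma \ref{l:fkg}, this probability can only decrease if we impose label $0$ on all even faces on and outside a diamond shaped circuit of radius about $2\rho$. Inside the circuit we then have the uniform height function with zero boundary values, and Theorem \ref{t:rsw}(b) applies.

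By the FKG inequality a probe is linked with conditional probability at least $p=c^3$, whatever the value of $T\ge64$. In the same way, given the even labels outside $u+[-20\rho,20\rho]^2$, there is a circuit in $u+([-2\rho,2\rho]^2\setminus[-\rho,\rho]^2)$ with probability at least $c^4$. Apply this for $\rho=10\cdot100^jn$, from the outside inwards, and take $T$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:good}]
Let $k=N/s^2$. The mirrors preserve the parity of faces, and they map balanced rows to balanced rows. Thus $\|f_Q\|^k/Z$ is the $\mu$-probability that each of the $k$ reflected squares contains an unbalanced row. Place the seam along the boundaries of these squares. Choose a row and a sign in each square, in at most $(Cm^4)^k$ ways. By \eqref{e:free}, it suffices to bound, for $P=km$ probes with disjoint boxes and fixed signs $\kappa_i$, the $\mu'$-probability of
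\begin{equation}\label{e:unbal}
\sum_{i=1}^P\kappa_i\sgn D_i\ge\#\{i:D_i=0\}.
\end{equation}
By Lemma \ref{l:probe} and Chernoff's bound, outside an event of probability $2e^{-cP}$ at least $pP/2$ probes are linked and at most $pP/8$ are not screened.

Condition on all even labels. No odd component crosses a screening circuit. Changing all odd labels inside such a circuit reverses the arrows inside it, and hence the sign of $D$. So the variables $\sgn D_i$ of the screened probes are conditionally independent and symmetric. By Hoeffding's inequality their contribution to the left side of \eqref{e:unbal} exceeds $pP/8$ with probability at most $e^{-cP}$.

Therefore \eqref{e:unbal} has probability at most $3e^{-cP}$, and
\[
\|f_Q\|^k/Z\le3\cdot4^{2L}(Cm^4e^{-cm})^k.
\]
This proves the proposition, since $k\ge L$.
\end{proof}

\section{Tortuosity and proof of Theorem \ref{th:upper}}\label{s:tort}

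The main result of this section is that the magnetization is close to a function that changes very little in a typical hop.

\begin{proposition}\label{p:test}
There are $K\ge2$, $\alpha\in(0,1/2)$ and $C$ with the following property. For every integer $J\ge1$, $r=K^{J+1}$ and $L\ge r^2$, there are $g:\Omega\to\R$ and $B\subset\Omega$ such that:
\begin{itemize}
\item[(a)] $0\le M-g\le2r$;
\item[(b)] a hop changes $g$ by at most $4r$, and by at most $Cr^{-\alpha}$ if neither of its two states is in $B$;
\item[(c)] $\pi(B)\le Cr^{-28}$, and $|B\cap\Omega_x|\le Cr^{-28}Z$ for every $x$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:upper}]
We may assume that $t$ is large. Take the largest $r=K^{J+1}$ with $r\le t^{1/(2+2\alpha)}$. Then $r^2\le L$ and $r\ge ct^{1/3}$. Proposition \ref{p:test} gives
\[
V(t)\le Ct(r^{-2\alpha}+r^{-26})+4r^2\le Ct^{1/(1+\alpha)} .
\]
By Lemma \ref{l:var} this proves the bound for $\pi$.

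Now start from $\mu$. Let $U$ be the set of states outside $B$ whose monopole is within distance $10t$ of the origin. By \eqref{e:charge}, $|U|\le Ct^2Z$. The number of hops up to time $t$ is dominated by a Poisson variable of mean $4t$. So trajectories with more than $10t$ hops contribute $O(1)$ to $\E_\mu|X_t|^2$. Counting measure is invariant, so at any time every state has probability at most $1/Z$. Hence the probability of making at most $10t$ hops and visiting $B$ is at most $C(1+4t)t^2r^{-28}\le Ct^{-6}$. It remains to consider the event $A$ that the process stays in $U$ up to time $t$.

We use Davies' method \cite{Dav}. Let $\cL_U$ be the restriction of the matrix $\cL$ to $U$, and let $\theta=\pm r^{\alpha}t^{-1/2}$. By (b), the symmetric part of $e^{-\theta g}\cL_Ue^{\theta g}$ has top eigenvalue at most $4(\cosh(Ct^{-1/2})-1)\le C/t$. Therefore $e^{-\theta g}e^{t\cL_U}e^{\theta g}$ has norm at most $C$ on $\ell^2(U)$, and
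\[
\E_\mu\big[e^{\theta(g(\sigma_t)-g(\sigma_0))};A\big]\le CZ^{-1}\sqrt{Z\,|U|}\le Ct .
\]
It follows that $\E_\mu[(g(\sigma_t)-g(\sigma_0))^2;A]\le Ctr^{-2\alpha}\log^2t$. By (a) and symmetry between the coordinates, $\E_\mu|X_t|^2\le Ct^{1/(1+\alpha)}\log^2t$.
\end{proof}

We turn to Proposition \ref{p:test}. Following the multiscale approach of \cite{AB,GL}, we shall make most hops short without shortening any long path. Put
\[
K=(2^{14}Tm)^2,\qquad\e=8/K,\qquad r_k=K^{k+1},\qquad s_k=r_k/64 ,
\]
where $m$ is a large power of two chosen in Lemma \ref{l:bad}. In a square of side $s_k$ the probes have size $n_k=4r_k/\sqrt K$. From now on $L\ge r_J^2$.

We use the three grids based at $j\lfloor L/3\rfloor(1,1)$, $j=0,1,2$. Modulo $s_k$, the coordinates of their base points are within $2$ of $0$, $s_k/3$ and $2s_k/3$, in some order. So each coordinate of a point is within $s_k/7$ of the boundary lines of at most one grid. Hence every point lies in a square of side $s_k$ of one of the grids, at distance at least $s_k/7$ from its boundary.

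For $1\le k\le J$, a state is \emph{$k$-good} if the following squares are all good: the squares of side $s_k$, in the three grids, all of whose vertices are at distance between $r_k/20$ and $r_k$ from the monopole. Define $w_0=1$ and
\[
w_k(\sigma)=\begin{cases}(1-\e)\,w_{k-1}(\sigma)&\text{if $\sigma$ is $k$-good,}\\(1+\e)\,w_{k-1}(\sigma)&\text{otherwise.}\end{cases}
\]
The \emph{$k$-cost} of a sequence of hops is the sum of $w_k$ over its states, the last one excepted.

\begin{lemma}\label{l:cost}
Let $0\le k\le J$. A sequence of hops that displaces the monopole by at least $r_k$ has $k$-cost at least $r_k$.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Let $k\ge1$ and write $r=r_k$ and $u=r_{k-1}\ge K$. Stop the sequence when the displacement first reaches $r$, and let $a,b\in\Z^2$ be the initial and final positions. Cut the sequence each time the monopole reaches distance $u$ from the previous cut point. This gives $q$ complete pieces and a remainder. Since $(q+1)(u+1)\ge Ku$, we have $q\ge K-2$.

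By induction each complete piece has $k$-cost at least $(1-\e)u$, and at least $(1+\e)u$ if it contains no $k$-good state. If $q\ge K+16$, the total is at least $(1-\e)(K+16)u\ge r$. If at most $K/4$ complete pieces contain a $k$-good state, the total is at least
\[
\big(q+\e(q-K/2)\big)u\ge\big(K-2+\e(K/2-2)\big)u\ge r .
\]

We show that no other case occurs. Otherwise $q<K+16$, and there are $k$-good states $\sigma,\sigma'$ in pieces $i,i'$ with $i'-i\ge K/4$. Let $x,x'$ be their monopole positions. Count the remainder as piece $q+1$. Any position $v$ in piece $j$ satisfies
\[
|v-a|\le j(u+1),\qquad|v-b|\le(q+3-j)(u+1).
\]
So $|v-a|+|v-b|\le r+20u$, while $|a-b|\ge r$. The whole trajectory thus lies in an ellipse with foci $a,b$, and its distance from the line $\ell$ through $a$ and $b$ is at most $\frac12(40ru+400u^2)^{1/2}\le n_k$. The same inequalities give
\[
r/5\le r/4-20u\le|x-x'|\le r+20u\le1.1\,r .
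\]

Let $y$ be the projection onto $\ell$ of the midpoint of $x$ and $x'$. Choose a square $Q$ of side $s_k$, in one of the grids, that contains $y$ at distance at least $s_k/7$ from its boundary. The projections of $x$ and $x'$ are at distance at least $r/10-n_k\ge2s_k$ from $y$. Every vertex of $Q$ is at distance between $r/10-n_k-\sqrt2s_k\ge r/20$ and $r$ from both $x$ and $x'$. So $Q$ is good for both $\sigma$ and $\sigma'$, contradicting Lemma \ref{l:string}.
\end{proof}

Let $B$ be the set of states that fail to be $k$-good for at least $J/4$ values of $k\in\{1,\dots,J\}$.

\begin{lemma}\label{l:bad}
If $m$ is large enough, then $B$ satisfies Proposition \ref{p:test}(c) with $r=r_J$.
\end{lemma}

\begin{proof}
Fix $x$. Let $B_x$ be the event that defines $B$ when the distances are measured from $x$. It depends only on the edges inside $\Lambda_x=x+[-2r,2r]^2$.

Let $z$ be any vertex, and consider a configuration in $B_x$ with divergence $\delta_x-\delta_z$. At $J/4$ or more levels it has a square that is not good. Squares of different levels are disjoint and do not contain $x$. At least a third of them belong to the same grid, and at most one contains $z$. So there are $j=\lceil J/12\rceil-1$ squares of one grid, at distinct levels, on each of which $f_Q=1$. They can be chosen in at most $3\cdot2^JC^j$ ways, with $C$ absolute. Complete them to a partition of $\T$ by single vertices. Lemma \ref{l:chess} and Proposition \ref{p:good} give
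\[
Z(x,z;B_x)\le48\cdot2^J(C\zeta)^jZ .
\]
Now $\zeta$ is exponentially small in $m$, while $K$ is polynomial in $m$. Fix $m$ so large that $2(C\zeta)^{1/12}\le K^{-30}$ and $n_1\ge n_0$. Then
\begin{equation}\label{e:twopoint}
Z(x,z;B_x)\le Cr^{-30}Z\qquad\text{for all }x,z .
\end{equation}

If $0\in\Lambda_x$, this gives $|B\cap\Omega_x|\le Cr^{-30}Z$. If $0\notin\Lambda_x$, Lemma \ref{l:switch} and \eqref{e:twopoint} give
\[
|B\cap\Omega_x|\le Cr^{-30}\sum_{z\in\partial\Lambda_x}|\Omega_z| .
\]
Together with \eqref{e:charge} this proves the bound for each $x$. Summing over $x$ instead, we get $|B|\le Cr^{-30}(r^2Z+r|\Omega|)\le Cr^{-28}|\Omega|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:test}]
Give a hop between $\sigma$ and $\sigma'$ the length $w_J(\sigma)+w_J(\sigma')$, and let $\operatorname{dist}$ be the resulting path distance on $\Omega$. A sequence of hops with displacement $R$ contains at least $\lfloor R/(r+1)\rfloor$ disjoint pieces with displacement at least $r$. So Lemma \ref{l:cost} gives
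\[
\operatorname{dist}(\sigma,\sigma')\ge\tfrac12|M(\sigma)-M(\sigma')|-r .
\]
Define $g(\sigma)=\min_{\sigma'}\{M(\sigma')+2\operatorname{dist}(\sigma,\sigma')\}$. Then (a) holds, and $g$ is $2$-Lipschitz for $\operatorname{dist}$. We always have $w_J\le2^J\le r$. Outside $B$,
\[
w_J\le(1-\e)^{3J/4}(1+\e)^{J/4}\le(1-\e)^{J/2}\le Cr^{-\alpha},\qquad\alpha=\frac{-\log(1-\e)}{2\log K}.
\]
This gives (b), and (c) is Lemma \ref{l:bad}.
\end{proof}

\section{An auxiliary motion and proof of Theorem \ref{th:lower}}\label{s:aux}

We let the monopole follow a trail on which $\sigma$ disagrees with a second configuration, in the spirit of \cite{JS,MW}. This motion never uses an edge twice, and its law stays comparable to $\pi$. We first check that there is room for it.

\begin{lemma}\label{l:chi}
The ratio $\chi=|\Omega|/Z$ tends to infinity with $L$.
\end{lemma}

\begin{proof}
Sample $\sigma$ from $\mu$, and at each vertex choose uniformly one of the two pairings of incoming with outgoing arrows. This splits the edges into oriented closed trails $\gamma$, which we call loops. Given the unoriented loops, their orientations are independent and uniform.

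Consider the loop through a fixed edge at the origin. Reversing its first $j$ edges, starting at the origin, gives an element of $\Omega$ for each $0\le j<|\gamma|$. An element of $\Omega$ arises from at most $C2^N$ triples $(\sigma,\text{pairing},j)$. Indeed, it leaves two choices of pairing at all but two vertices, and a loop visits a vertex at most twice. So this loop has mean length at most $C\chi$, and by symmetry
\begin{equation}\label{e:loops}
\E\sum_\gamma|\gamma|^2\le CN\chi .
\end{equation}

Let $I$ be a straight dual segment of length $\rho=\lfloor\sqrt L\rfloor$, and let $\Phi_I(\gamma)$ be the net number of times that $\gamma$ crosses it. We claim that $\sum_I\Phi_I(\gamma)^2\le4|\gamma|^2$, the sum being over all translates of $I$. If $|\gamma|\ge L$, the sum is at most $\rho^2|\gamma|$. If $|\gamma|<L$, then $\Phi_I(\gamma)$ is a difference of two winding numbers. The winding number around a face is bounded by the number of edges of $\gamma$ crossing its row, and also by the number crossing its column. So the squares of the winding numbers sum to at most $|\gamma|^2$, and the claim follows. By \eqref{e:loops}, the height increment along $I$ has second moment at most $C\chi$ under $\mu$.

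Let $W=(W_1,W_2)\in\Z^2$ be the fluxes of $\sigma$ through a vertical and a horizontal cut of the torus. Since $W_1=M/L$, \eqref{e:loops} also gives $\mu(|W|^2)\le C\chi$. Condition on the edges that cross two antipodal vertical mirrors. This determines $W_1$ and makes $W_2$ a difference of two independent variables with the same law. Hence $\mu(W=(w_1,w_2))\le\mu(W=(w_1,0))$. Repeating this in the other direction shows that $0$ is a most likely value of $W$. So $\mu(W=0)\ge c/\chi$ by Chebyshev's inequality. Given $W=0$, the height function is single valued and uniform. Theorem \ref{t:rsw}(a) now gives $c\chi^{-1}\log\rho\le C\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Put $n=\lceil\sqrt t\,\rceil$. Consider the pairs $(\sigma,\sigma')$ such that $\sigma\in\Omega_x$ and $\dv\sigma'=\delta_z-\delta_x$ for some $x,z$. Each $\sigma$ occurs in exactly $|\Omega|$ pairs. Let $H$ be the set of edges where $\sigma$ and $\sigma'$ disagree, oriented as in $\sigma$. It has divergence $2\delta_x-\delta_0-\delta_z$.

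For $x\notin\{0,z\}$, a \emph{decoration} of the pair consists of a maximal pairing of incoming with outgoing edges of $H$ at every vertex, and a mark on one of the two unpaired outgoing edges at $x$. Give it weight $2^{-k}$, where $k$ is the number of vertices of degree four in $H$. The total weight of the decorations of a pair is between $1$ and an absolute constant.

Suppose that the marked edge goes from $x$ to $y\notin\{0,z\}$. Reverse it in both configurations; for $\sigma$ this is a hop. At $x$, pair the reversed edge with the other unpaired edge. At $y$, detach it from its partner and mark the partner. This map on decorated pairs is injective and preserves weights.

By \eqref{e:charge} and Lemma \ref{l:chi}, if $L$ is large then in at least half of the pairs $x$ is at distance more than $n$ from both $0$ and $z$. Sample a decoration of such a pair according to the weights, and apply the map $n$ times. We obtain states $\sigma^0,\dots,\sigma^n$ joined by hops, and the law of each is at most $C\pi$.

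The monopole follows a trail, so it visits at least $(n+1)/3$ vertices. The average of its squared displacement over the $n$ steps is therefore at least $cn$. By symmetry between the coordinates, there is $j\le n$ with $\E(M(\sigma^j)-M(\sigma^0))^2\ge cn$. Write $M=g+(M-g)$ for an arbitrary $g$. The Cauchy--Schwarz inequality along the path gives
\[
cn\le C\big(n^2\cE(g)+\pi((M-g)^2)\big).
\]
So $V(t)\ge ct^{1/2}$, and Lemma \ref{l:var} concludes the proof.
\end{proof}

\section{Unpredictable strings and proof of Theorem \ref{th:high}}\label{s:high}

In this section $d\ge3$ and distances are in the supremum norm. We write $A^+$ for the set of vertices within distance one of $A$. Constants $C$ depend only on $d$, and constants $C_S$ may also depend on $S$. We take first $S$ and then $L$ large, and put $n=L/32$.

For a self-avoiding path $\eta$ from $0$ and a vertex $x\in\eta$, let $\eta[x]$ be the unit flow along $\eta$ from $0$ to $x$. If $\sigma\in\Omega_0$ and all steps of $\eta$ are allowed in $\sigma$, then the monopole can follow $\eta$, and it reaches $x$ in the state $\sigma-\eta[x]$. The main result of this section says that we can choose $\eta$ so that these states are evenly spread.

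\begin{proposition}\label{p:transport}
There is $\Omega'\subset\Omega_0$ with $|\Omega'|\ge Z/2$ such that the following holds. For each $\sigma\in\Omega'$ there is a random self-avoiding path $\eta\subset[-4n,4n]^d$ from $0$ to $\{x_1=3n\}$, all of whose steps are allowed in $\sigma$, and the function
\[
\rho(\tau)=\sum_{\sigma\in\Omega'}\E\,\#\{x\in\eta:\ x_1\ge n,\ \sigma-\eta[x]=\tau\}
\]
satisfies $\sum_{\tau\in\Omega}\rho(\tau)^2\le C_Sn^{2-d}Z$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:high}]
The upper bound is in Lemma \ref{l:var}. For the lower bound fix $g$, and put $f=M-g$ and $\varphi(a)=(1-|a-2n|/n)_+$. Let $x^0,\dots,x^J$ be the vertices of $\eta$, and let $\tau_i=\sigma-\eta[x^i]$. Put $\varphi_i=\varphi((x_1^i+x_1^{i+1})/2)$ for $0\le i<J$, and $\varphi_{-1}=\varphi_J=0$. Then
\[
\sum_{i<J}\varphi_i\big(M(\tau_i)-M(\tau_{i+1})\big)=\sum_{k=0}^{3n-1}\varphi(k+\tfrac12)=n .
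\]
We have $|\varphi_i-\varphi_{i-1}|\le1/n$, and both terms vanish unless $x^i_1\ge n$. Summing by parts in the contribution of $f$, we obtain
\[
n\le\sum_{i:\,x_1^i\ge n}\big(|\nabla g|(\tau_i)+|f(\tau_i)|/n\big).
\]
Average over $\eta$ and sum over $\sigma\in\Omega'$. By \eqref{e:charge}, $|\Omega|\le C_Sn^dZ$. So the Cauchy--Schwarz inequality and Proposition \ref{p:transport} give
\[
\tfrac12nZ\le\Big(|\Omega|\sum_\tau\rho(\tau)^2\Big)^{1/2}\Big(\sqrt{2\cE(g)}+\tfrac1n\sqrt{\pi(f^2)}\Big)\le C_SnZ\Big(\cE(g)+\frac{\pi(f^2)}{n^2}\Big)^{1/2}.
\]
Hence $V(t)\ge t/C_S$ for $t\le L^2$, and we apply Lemma \ref{l:var}.
\end{proof}

To prove Proposition \ref{p:transport} we let $\eta$ follow a random reference path, with local detours around the edges that it cannot cross. We need three lemmas.

An \emph{extended configuration} $\xi$ is an antisymmetric function with values in $\{-S-1,\dots,S+1\}$. A vertex is \emph{critical} for $\xi$ if it is an endpoint of an edge with $|\xi|\ge S-1$.

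\begin{lemma}\label{l:peierls}
There is $\beta=\beta(d,S)$, tending to zero as $S\to\infty$, with the following property. Let $x\in\T$ and $U\subset\T$. Consider the extended configurations with $\dv\xi=\delta_0-\delta_x$ such that all vertices of $U$ are critical, and $|\xi|\le S$ on all edges with an endpoint outside $U$. There are at most $C_S\beta^{|U|}Z$ of them.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:chess} to single vertices, with the extended set of values. Attach the function $1$ to $0$ and $x$. To the other vertices of $U$ attach the indicator $f_1$ that the vertex is critical and obeys the ice rule. To the remaining vertices attach the indicator $f_0$ that the ice rule holds and all incident values lie in $[-S,S]$. Since $\|f_0\|^N=Z$, it suffices to bound $\|f_1\|/\|f_0\|$.

Consider a divergence free extended configuration in which every vertex is critical. At each vertex with even coordinates, choose an incident edge with $|\xi|\ge S-1$ and record its value. There are at most $(12d)^{N/2^d}$ possibilities. A plaquette contains at most one vertex with even coordinates, so it contains at most one chosen edge. Hence some spanning tree avoids all chosen edges. The configuration is determined by its values on the $(d-1)N+1$ edges off the tree, so
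\[
\|f_1\|^N\le(12d)^{N/2^d}(2S+3)^{(d-1)N+1-N/2^d}.
\]

To bound $Z$ from below, start from the configuration with $\sigma(v,v+e_i)=S-\lfloor S\rfloor$ for all $v$ and $i$. Add integer circulations between $0$ and $S/(4d)$ around the plaquettes spanned by $e_1$ and $e_j$, $j\ge2$, omitting those in one layer $\{L-1\le v_1\le L\}$. The results are distinct elements of $\Omega_0$, so $Z\ge(S/4d)^{(d-1)N(1-1/L)}$. For $L\ge d2^{d+1}$ we conclude that $\|f_1\|/\|f_0\|\le CS^{-2^{-d-1}}$.
\end{proof}

For $\sigma\in\Omega_0$, call a vertex \emph{saturated} if it is an endpoint of an edge with $|\sigma|=S$. A \emph{cluster} is a component of the saturated vertices, two of them being adjacent if their distance is one. Let $\Omega'$ be the set of $\sigma\in\Omega_0$ whose clusters all have at most $n/2$ vertices. By Lemma \ref{l:peierls}, $\mu(\Omega_0\setminus\Omega')\le C_SN(C\beta)^{n/2}\le1/2$.

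\begin{lemma}\label{l:detour}
If $\sigma\in\Omega'$ and $\cC$ is a cluster, then any vertex of $\cC^+$ is joined to any other by a path of allowed steps in $\cC^+$.
\end{lemma}

\begin{proof}
Let $W$ be the set of vertices that can be reached in this way from a given vertex of $\cC^+$. Put $\omega(u,v)=\mathbf 1_W(u)-\mathbf 1_W(v)$ on edges with both endpoints in $\cC^+$, and $\omega=0$ on all other edges. If $\omega(u,v)=1$ then $\sigma(u,v)=-S$. So $u,v\in\cC$, and every plaquette containing this edge lies in $\cC^+$. Thus $\omega$ has zero circulation around every plaquette. It is supported in a box of side less than $L/2$, so it is a gradient on $\T$. As $\dv\sigma=0$, we get
\[
0=\sum_{(u,v):\,\omega(u,v)=1}\sigma(u,v)=-S\,\#\{(u,v):\omega(u,v)=1\}.
\]
So $\omega=0$. Since $\cC^+$ is connected, $W=\cC^+$.
\end{proof}

The reference path is a version of the construction in \cite{HM}. Let $v$ and $v_{j,k}$, $j,k\ge0$, be independent and uniform in $[-1,1]^{d-1}$. For integers $0\le i\le3n$ put
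\[
y(i)=\sum_{l=0}^{i-1}\Big(\frac v2+\frac1{16}\sum_{j\ge0}2^{-j/4}v_{j,\lfloor l/2^j\rfloor}\Big).
\]
Then $y$ is $1$-Lipschitz. Let $y'$ be an independent copy, and put $\Delta_i=y(i)-y'(i)$ and $\psi_i=e^{-|\Delta_i|}$.

\begin{lemma}\label{l:overlap}
There is $\e_0=\e_0(d)>0$ such that, for $0\le i\le3n$,
\[
\E\Big[\psi_i\exp\Big(\e_0\sum_{l=0}^{3n}\psi_l\Big)\Big]\le C(i+1)^{1-d}.
\]
\end{lemma}

\begin{proof}
The exponential is at most $\sum_{p\ge0}\e_0^p\sum_{l_1\le\dots\le l_p}\psi_{l_1}\cdots\psi_{l_p}$. Insert $i$ into the list of times. Starting from time $0$, this gives $p+1$ consecutive intervals of lengths $g_1,\dots,g_{p+1}\ge0$, and the first $q$ lengths sum to $i$ for some $q$. Since $\Delta_0=0$, the product of the $\psi$'s is at most $\prod_ke^{-|\delta_k|/2}$, where $\delta_k$ is the increment of $\Delta$ over the $k$-th interval.

If $w$ is uniform in $[-1,1]^{d-1}$, then $\E e^{-|aw+z|/2}\le C(1+a)^{1-d}$ for all $a\ge0$ and $z$. An interval of length $g\ge1$ contains a dyadic interval of length $2^j\ge g/4$. The corresponding variable $v_{j,\cdot}$ enters the increment over this interval with coefficient $2^{3j/4}/16$, and enters no other increment.

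Let $g_*$ be the largest of $g_1,\dots,g_q$. For each other interval, integrate its dyadic variable. This gives a factor at most $C(1+g_k)^{-3(d-1)/4}\le C(1+g_k)^{-3/2}$. For the remaining interval integrate $v$. This gives a factor at most $C(1+g_*)^{1-d}\le C((p+1)/(i+1))^{d-1}$. Now sum over $q$, over the index of $g_*$, and over the other lengths, which determine $g_*$. The expectation is at most
\[
(i+1)^{1-d}\sum_{p\ge0}\e_0^p\,C^{p+1}(p+1)^{d+1},
\]
and the series converges for small $\e_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:transport}]
Let $\Gamma$ be the lattice path that visits the points $(i,\lfloor y(i)\rfloor)$ in order, changing one coordinate at a time. Fix $\sigma\in\Omega'$. A step of $\Gamma$ that is not allowed lies in a cluster $\cC$. Replace it by a shortest path of allowed steps in $\cC^+$, breaking ties by a fixed rule. This is possible by Lemma \ref{l:detour}. Then erase loops chronologically, and call the result $\eta$.

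Take an independent copy $\Gamma'$, and let $\eta'$ be the path built from $\Gamma'$ and $\sigma'$. Then $\sum_\tau\rho(\tau)^2$ is the expected number of triples $(\sigma,\sigma',x)$ with $x\in\eta\cap\eta'$, $x_1\ge n$ and $\sigma-\eta[x]=\sigma'-\eta'[x]$. Fix $\Gamma,\Gamma'$. To each such triple associate
\[
\xi=\sigma+\eta'[x]=\sigma'+\eta[x].
\]
This is an extended configuration with divergence $\delta_0-\delta_x$. It agrees with $\sigma$ off $\eta'$ and with $\sigma'$ off $\eta$. Every vertex that is saturated for $\sigma$ or $\sigma'$ is critical for $\xi$.

An \emph{island} is a component of the critical vertices of $\xi$, two of them now being adjacent if their distance is at most two. The sets $I^+$ of distinct islands are disjoint. Every vertex of $\eta$ lies on $\Gamma$, or in $I^+$ for an island $I$ that meets $\Gamma$. Consequently, if $I^+$ meets $\eta$ then it meets $\Gamma$. The same holds for $\eta'$ and $\Gamma'$. Call $I$ \emph{shared} if $I^+$ meets both $\Gamma$ and $\Gamma'$, and let $U$ be the union of the shared islands. We make three observations.

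(1) An edge with $|\xi|=S+1$ belongs to both $\eta$ and $\eta'$, so its endpoints are in $U$.

(2) Either $x\in\Gamma\cap\Gamma'$ or $x\in U^+$.

(3) Given $\xi$ and $x$, there are at most $C^{|U|}$ pairs $(\sigma,\sigma')$. To see this, specify $\sigma-\xi$ and $\sigma'-\xi$ on the edges that touch $U^+$. If an island $I$ meets $\Gamma$ and is not shared, then $I^+$ avoids $\eta'$, so $\sigma=\xi$ on the edges that touch $I^+$. Thus $\sigma$ is known around every island that meets $\Gamma$. This determines the steps of $\Gamma$ that are not allowed, their clusters and their detours, and hence $\eta$. Likewise $\eta'$ is determined, and then so are $\sigma$ and $\sigma'$.

We now sum over the family of shared islands and over $x$, and count the $\xi$ with Lemma \ref{l:peierls}. Let $\sum_I$ run over all sets $I$ that are connected in the sense used for islands and for which $I^+$ meets both $\Gamma$ and $\Gamma'$. Let $R=[n,4n]\times[-4n,4n]^{d-1}$. The number of triples is at most
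\begin{equation}\label{e:count}
C_SZ\Big(|\Gamma\cap\Gamma'\cap R|+\sum_I|I^+\cap R|\,(C\beta)^{|I|}\Big)\exp\Big(\sum_I(C\beta)^{|I|}\Big).
\end{equation}

If $|I|=k$, then $I^+$ has diameter at most $2k$. So there is a time $i$ such that $I^+$ comes within distance two of $(i,y(i))$, and $|\Delta_i|\le12k$. If $I^+$ meets $R$, then also $n\le4k(i+1)$. For given $i$ and $k$ there are at most $C^k$ such sets. A vertex of $\Gamma\cap\Gamma'$ can be treated as a set with $k=1$. Use the bound $\mathbf 1_{\{|\Delta_i|\le12k\}}\le e^{12k}\psi_i$ and sum over $k$. If $S$ is large, so that $\beta$ is small, then \eqref{e:count} is at most
\[
C_SZ\sum_{i=0}^{3n}\Big(\frac{i+1}n\Big)^{d-1}\psi_i\exp\Big(\e_0\sum_{l=0}^{3n}\psi_l\Big).
\]
By Lemma \ref{l:overlap}, its expectation is at most $C_Sn^{2-d}Z$.
\end{proof}

\end{document}
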